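\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\umod}{\operatorname{\underline{mod}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\add}{\operatorname{add}}
\renewcommand{\L}{\Lambda}
\renewcommand{\P}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\xto}{\xrightarrow}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Components of wild selfinjective algebras]{Auslander--Reiten components of wild selfinjective algebras}
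\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\L$ be an indecomposable selfinjective algebra which satisfies the finite generation hypotheses of the theory of support varieties, and whose Nakayama functor has finite order on each indecomposable module. We prove that if $\L$ is wild, then every component of its stable Auslander--Reiten quiver is a tube or is of the form $\Z A_\infty$. This extends Erdmann's theorem on wild blocks of finite groups to the whole setting in which Erdmann, Holloway, Snashall, Solberg and Taillefer proved Webb's theorem. In particular it holds for all blocks of finite group schemes. Euclidean components are excluded for wild selfinjective algebras without any further hypothesis.
\end{abstract}
\maketitle

\section*{Introduction}

In 1982, Webb \cite{W} showed that the tree class of a stable Auslander--Reiten component of a modular group algebra is a finite or infinite Dynkin diagram or a Euclidean diagram. In 1995, Erdmann \cite{E} proved that for a wild block only the diagram $A_\infty$ occurs. Thus a single component of any other shape forces the whole block to have finite or tame type.

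Webb's theorem is now known far beyond groups. Erdmann, Holloway, Snashall, Solberg and Taillefer \cite{EHSST} proved it for selfinjective algebras under finite generation hypotheses on Hochschild cohomology, and Kerner and Zacharia \cite{KZ} treated modules of finite complexity. Erdmann's theorem has been harder to extend, since its proof depends on subgroups and on the description of tame blocks by their defect groups. For finite group schemes, Farnsteiner \cite{F} showed that a component whose variety has dimension at least three is of the form $\Z A_\infty$. Quantum complete intersections were settled in \cite{BE}, and there are results on Frobenius--Lusztig kernels \cite{K} and on Euclidean components for particular algebras \cite{S}. To our knowledge, the question for varieties of dimension two was open even for finite group schemes.

In this paper we prove Erdmann's theorem under exactly the hypotheses used for Webb's theorem in \cite{EHSST}. These are the following, where $\nu$ is the Nakayama functor and $\mathfrak r$ is the radical of $\L$.
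\begin{itemize}
\item[\textbf{Fg}] There is a commutative Noetherian graded subalgebra $H$ of $\HH^*(\L)$ with $H^0=\HH^0(\L)$, such that $\Ext^*_\L(\L/\mathfrak r,\L/\mathfrak r)$ is a finitely generated $H$-module.
\item[\textbf{N}] Each indecomposable module $M$ satisfies $\nu^nM\simeq M$ for some $n\geq1$.
\end{itemize}

\begin{mainthm}
Let $\L$ be an indecomposable selfinjective algebra satisfying \emph{\textbf{Fg}} and \emph{\textbf{N}}. If $\L$ is wild, then every component of its stable Auslander--Reiten quiver is a tube or is isomorphic to $\Z A_\infty$.
\end{mainthm}

The first section needs neither hypothesis. We show there that $\L$ is not wild if some proper extension closed subcategory of the stable category contains almost all indecomposable modules of each dimension. This excludes Euclidean components at once. The second section collects what we need about varieties and additive functions.

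The next four sections study a component $\Z A_\infty^\infty$ or $\Z D_\infty$. We show in the third and fourth sections that the cone of an irreducible map lies at the mouth of a tube which behaves like the torsion sheaves at a smooth point of a curve. This gives a twist $W\mapsto W(-1)$. In the fifth section we compare the twist with $\tau$ on the component. In the sixth we deduce that only finitely many indecomposable modules of each dimension have a nonzero map to the mouth of the tube. The idea is borrowed from vector bundles on curves, where Serre duality produces Higgs fields with prescribed residues. The final section contains the proof of the theorem and its application to Hopf algebras.

We now fix the notation. Throughout, $\L$ is an indecomposable, non-simple, finite dimensional selfinjective algebra over an algebraically closed field $k$, and modules are finite dimensional. We write $\Hom$ for morphisms in the stable category $\umod\L$ and $\hom$ for $\dim_k\Hom$. The shift is $[1]=\Omega^{-1}$, so that $\tau=\nu[-2]$. Serre duality takes the form
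\[\Hom(A[-1],\tau B)\simeq D\Hom(B,A).\]
In a triangle $A\xto{f}B\xto{c}C\to A[1]$ we call $c$ the \emph{cone map} of $f$ and $A$ the \emph{fibre} of $c$. An \emph{almost split class} is the connecting map of an almost split triangle. Our general reference is \cite{ARS}. Results of \cite{EHSST} are numbered as in the preprint of November 2003.

\section{Representation type and extension closed subcategories}

In this section we do not assume \textbf{Fg} or \textbf{N}. Recall that $\L$ is \emph{wild} if there is a $\L$-$k\langle x,y\rangle$-bimodule $B$, free of finite rank on the right, such that $B\otimes-$ preserves indecomposability and reflects isomorphism classes of finite dimensional modules. We may assume that $\L$ is basic.

We count parameters by transcendence degrees, as in \cite{BR}. Fix an algebraically closed extension $\K$ of $k$ of infinite transcendence degree. For a $\K\otimes\L$-module $W$, let $t(W)$ be the least transcendence degree over $k$ of an algebraically closed subfield over which $W$ is defined. The same notation applies to a module with a given map from a simple module. A first order statement about modules of fixed dimensions holds over an algebraically closed subfield containing its coefficients if and only if it holds over $\K$.

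Call a simple module $S$ \emph{sparse} if there is a constant $\gamma$ such that $t(W)\leq\gamma\dim W$ for all indecomposable $\K\otimes\L$-modules $W$ containing $S$.

\begin{lem}\label{lem:sparse}
Let $S$ be simple. Suppose that there is a constant $\gamma$ such that
\[\min\{t(W),t(W/S)\}\leq\gamma\dim W\]
whenever $S\subset W$ and both $W$ and $W/S$ are indecomposable. Then $S$ is sparse.
\end{lem}
\begin{proof}
Consider pairs $(W,s)$, where $s\colon S\to W$ is a monomorphism. Such a pair is obtained from $W$ by choosing a vector, and from $W/S$ by choosing a class in $\Ext^1(W/S,S)$. Both spaces have dimension at most a constant times $\dim W$. So there is a constant $\gamma'$ such that
\begin{equation}\label{eq:pair}
t(W,s)\leq\gamma'(\dim W-1)
\end{equation}
whenever $W$ and $W/S$ are indecomposable.

Call a pair \emph{reduced} if no proper direct summand of $W$ contains $s(S)$. We prove \eqref{eq:pair} for all reduced pairs by induction on $\dim W$. The case $W=S$ is clear. If $W=W_1\oplus W_2$ properly, then $s=(s_1,s_2)$ and both pairs $(W_i,s_i)$ are reduced. If $W/S=Z_1\oplus Z_2$ properly, let $W_i$ be the preimage of $Z_i$. Then $W$ is the pushout of $W_1\leftarrow S\to W_2$. Both pairs $(W_i,s)$ are reduced, since a direct complement of a submodule of $W_i$ containing $S$ also splits off $W$. In either case the two smaller pairs determine $(W,s)$, and
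\[(\dim W_1-1)+(\dim W_2-1)\leq\dim W-1.\]
This proves \eqref{eq:pair}. A pair with $W$ indecomposable is reduced, so $S$ is sparse.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $\P$ be a proper full subcategory of $\umod\L$ which contains $0$ and is closed under isomorphisms and extensions. If only finitely many indecomposable modules of each dimension lie outside $\P$, then $\L$ is not wild.
\end{thm}
\begin{proof}
Some simple module $S$ is not in $\P$. If $S\subset W$, then $W$ or $\Omega(W/S)$ is not in $\P$. So if $W$ and $W/S$ are indecomposable and $\dim W$ is fixed, one of them belongs to a finite list of modules. This statement remains true over $\K$. Hence $S$ is sparse by Lemma \ref{lem:sparse}.

Now let $S$ be any sparse simple module, and let $S'$ be simple with $\Ext^1(S,S')\neq0$. Suppose that $S'\subset W$, with $W$ and $W/S'$ indecomposable. The long exact sequence shows that $S$ embeds in $W/S'$ or that $\Ext^1(S,W)\neq0$. In the second case $S$ embeds in the indecomposable module $\Omega^{-1}W$. Moreover $t(W)\leq t(\Omega^{-1}W)$ and $\dim\Omega^{-1}W\leq\dim\L\cdot\dim W$. So $S'$ is sparse by Lemma \ref{lem:sparse}. The quiver of an indecomposable selfinjective algebra is strongly connected, so all simple modules are sparse. Thus $t(W)\leq\gamma\dim W$ for all indecomposable $W$ and one constant $\gamma$.

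Suppose that $\L$ is wild, with bimodule $B$ of rank $r$. Let $M$ be a pair of $n\times n$ matrices with algebraically independent entries in $\K$. Then $W=B\otimes M$ is indecomposable of dimension $rn$. If $W$ is defined over the algebraically closed field $L$, then $W\simeq B\otimes M'$ for a pair $M'$ over $L$. Hence $M$ is conjugate to $M'$, and $2n^2\leq\operatorname{trdeg}_kL+n^2$. So $n^2\leq\gamma rn$ for all $n$, a contradiction.
\end{proof}

\begin{thm}\label{thm:euclid}
If $\L$ has a stable component $\C\simeq\Z\Delta$ with $\Delta$ a Euclidean quiver, then $\L$ is not wild.
\end{thm}
\begin{proof}
Label the vertices $(v,n)$, with arrows $(v,n)\to(w,n)\to(v,n+1)$ for each arrow $v\to w$ of $\Delta$. Let $\mu$ be a positive radical vector of $\Delta$. For a function $p$ on $\C$, let $d(v,n)$ be the sum of $p$ over the two ends of the mesh starting at $(v,n)$, minus its sum over the middle. Put
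\[\partial_n=\sum_w\Bigl(\mu_w-\sum_{v\to w}\mu_v\Bigr)p(w,n).\]
Then $\partial_n-\partial_{n+1}=\sum_v\mu_vd(v,n)$. Where $d$ vanishes, $p(-,n)$ evolves by a Coxeter transformation. A power of this transformation adds a fixed nonzero multiple of $\partial_n\mu$; see \cite{DR}. Hence a non-negative additive function on $\C$ has $\partial_n=0$ and is bounded.

This applies to $\hom(W,-)$ for each indecomposable $W$ outside $\C\cup\C[-1]$. For $X$ in $\C$ and $p=\hom(X,-)$, the function $d$ is non-negative, nonzero and finitely supported. So $\partial_n\neq0$ for $n\gg0$ or for $n\ll0$, and $\hom(X,\tau^nX)$ tends to infinity in one direction. As $\hom(X,\tau^nX)=\hom(\tau^{-n}X,X)$, it follows that $\dim\tau^nX\to\infty$ in both directions. So $\C\cup\C[-1]$ has only finitely many modules of each dimension. Now fix $X$, and apply Theorem \ref{thm:criterion} to the modules $W$ for which $\hom(W,\tau^nX)$ is bounded.
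\end{proof}

\section{Periodic modules and additive functions}

From now on we assume \textbf{Fg} and \textbf{N}, and we work in $\umod\L$. We write $V(M)$ for the variety of $M$ over $H$. The following facts are in \cite[1.4, 1.5, 3.3, 4.3, 6.1]{EHSST} and \cite[3.7]{SS}.
\begin{itemize}
\item[(V1)] $\Ext^*(M,M')$ is finitely generated over $H$. The variety $V(M)$ is invariant under $[1]$ and constant on stable components. It is trivial only if $M$ is projective.
\item[(V2)] For $\eta$ in $H^n$, $n>0$, there is a triangle $M[-n]\xto{\eta}M\to M_\eta\otimes M\to M[1-n]$, and $V(M_\eta\otimes M)=V(\eta)\cap V(M)$.
\item[(V3)] If $V(M)\cap V(M')$ is trivial, then $\Hom(M,M')=0$.
\item[(V4)] If $\dim V(M)\leq1$, then $M$ is a direct sum of $\Omega$-periodic modules.
\end{itemize}
We call $M$ \emph{periodic} if $\dim V(M)\leq1$. By (V2), for each line $L$ in $V(M)$ there is a module $W$ with $V(W)=L$ in the thick subcategory generated by $M$. Necessarily $\Hom(W,M[n])\neq0$ for some $n$.

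The \emph{translates} of $M$ are the modules $\tau^iM[j]$. By (V4) and \textbf{N}, a periodic module $W$ has only finitely many translates up to isomorphism. Let $W^\sharp$ be their direct sum, and put
\[\varphi_W(Z)=\hom(W^\sharp,Z)=\hom(Z,W^\sharp).\]
For a map $f$, let $\rk_Wf$ be the rank of $\Hom(W^\sharp,f)$, which is also the rank of $\Hom(f,W^\sharp)$. For a triangle $A\xto{f}B\xto{c}U\xto{\delta}A[1]$ we have
\begin{equation}\label{eq:rank}
\varphi_W(U)=\varphi_W(A)+\varphi_W(B)-2\rk_Wf,
\end{equation}
and
\begin{equation}\label{eq:half}
\rk_Wc=\rk_W\delta=\tfrac12\varphi_W(U)\qquad\text{if }\varphi_W(A)=\varphi_W(B).
\end{equation}
Let $\bar\varphi_W$ be $\varphi_W$ divided by the number of translates of $W$. If $W$ and $P$ are both periodic, then $\bar\varphi_W(P)=\bar\varphi_P(W)$.

Let $\C$ be a stable component of non-periodic modules. By \cite{Z} it has the form $\Z\Delta$. The functions $\varphi_W$ are additive and $\tau$-invariant on $\C$, and some of them are nonzero. By \cite{HPR}, $\Delta$ is therefore Euclidean or one of $A_\infty$, $A_\infty^\infty$, $D_\infty$. This is the argument for Webb's theorem used in \cite{EHSST}.

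\emph{Until the end of Section \ref{sec:higgs} we fix a non-periodic component $\C$ isomorphic to $\Z A_\infty^\infty$ (type $A$) or to $\Z D_\infty$ (type $D$).} In type $A$ we label the modules $X_{ij}$, with arrows from $X_{ij}$ to $X_{i+1,j}$ and $X_{i,j+1}$, and with $\tau X_{ij}=X_{i-1,j-1}$. In type $D$ we use the same labels for $i\geq j$. There are then two further $\tau$-orbits, whose members we call \emph{tips}. We let $Y$ and $Y'$ be the two tips which are successors of $X_{11}$. Each $\varphi_W$ is constant on the modules $X_{ij}$, and takes half of that value on the tips.

Let $\rad^\infty$ be the intersection of the powers of the radical of $\umod\L$. A map between a module in $\C$ and an indecomposable module outside $\C$ lies in $\rad^\infty$. Since $\Delta$ is a tree, $\C$ modulo $\rad^\infty$ is the mesh category of $\Z\Delta$. This follows from covering theory (\cite{R}, \cite[Theorem B]{CLT}) on deleting the projective vertices. We use the following consequences.
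\begin{itemize}
\item[(M1)] A map between modules in $\C$ lies in $\rad^\infty$ unless there is a path from its source to its target. A map along an arrow is irreducible or lies in $\rad^\infty$.
\item[(M2)] A composite of irreducible maps from $X_{ij}$ to $X_{i'j'}$ is not in $\rad^\infty$. In type $D$ we assume here that $j'\leq i$, so that no path meets a tip.
\item[(M3)] In type $D$, put $Y_t=\tau^tY$ for even $t\geq0$ and $Y_t=\tau^tY'$ for odd $t\geq0$. The $Y_t$ are exactly the tips with a map to $Y$ outside $\rad^\infty$.
\end{itemize}

An almost split triangle with two middle terms is a homotopy cartesian square. So let $X_{i-1,j}\to X_{ij}$ be irreducible with cone map $c$, and let $b\colon X_{i,j-1}\to X_{ij}$ be irreducible. Then there is an irreducible map $X_{i-1,j-1}\to X_{i,j-1}$ with cone map $cb$. We call this \emph{moving down the ladder}. In type $A$ we can likewise move up the ladder, and exchange the two coordinates.

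\section{Cones of irreducible maps}

Fix an irreducible map $a$ and a triangle
\[X_{00}\xto{a}X_{10}\xto{c}C\xto{\delta}X_{00}[1].\]
In this section we determine all maps between the translates of $C$. We begin with the triangulated form of a classical property of irreducible maps; see \cite[V.5]{ARS}.

\begin{lem}\label{lem:waist}
Let $c'\colon B\to U$ be the cone map of an irreducible map $A\to B$, and let $g\colon Z\to U$ be any map. Then $g$ factors through $c'$, or $c'$ factors through $g$.
\end{lem}
\begin{proof}
Pulling back the triangle along $g$ gives a factorisation $A\to P\to B$ of the irreducible map. If $A\to P$ is a split monomorphism, then $g$ factors through $c'$. Otherwise $P\to B$ is a split epimorphism, and $c'$ factors through $g$.
\end{proof}

\begin{prop}
The module $C$ is indecomposable, and $V(C)$ is a line.
\end{prop}
\begin{proof}
The inclusion of a nonzero summand of $C$ cannot factor through $c$, since then $c$ would be a split monomorphism and $a$ would vanish. So $c$ factors through every nonzero summand of $C$. As $c\neq0$, the module $C$ is indecomposable.

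Let $L$ be a line in $V(C)$, and choose $W$ with $V(W)=L$ and $\varphi_W(C)>0$. By \eqref{eq:half} there is a map $g\colon W^\sharp\to C$ with $\delta g\neq0$. So $c$ factors through $W^\sharp$. If $W'$ is chosen in the same way for a line $L'$ in $V(C)$, then $\rk_{W'}c>0$. Hence $\Hom(W'^\sharp,W^\sharp)\neq0$, and $L=L'$ by (V3).
\end{proof}

Let $\cS$ be the set of translates of $C$, and put $\varphi=\varphi_C$. Choose a homogeneous element $\xi$ in $H$ of positive degree which does not vanish on $V(C)$. By (V2) it is invertible on modules with variety $V(C)$. Passing to a power, we assume that $\xi$ has degree $N=2m$, where $m$ is even and $\nu^m$ fixes all modules in $\C$ and $\cS$. This is possible because an automorphism of $\C$ which fixes $X_{00}$ and $X_{10}$ has order at most two. Thus $\tau^m$ and $[-N]$ agree on these modules, and they fix the members of $\cS$.

For $l\geq0$ put $c_l=\xi^{-l}c[lN]\colon X_{10}[lN]\to C$. These are cone maps of irreducible maps, and $c_l=c_{l+1}\xi$. Call a map $Z\to C$ \emph{high} if it factors through no $c_l$. By Lemma \ref{lem:waist}, every $c_l$ factors through every high map. The images of the maps $\Hom(Z,c_l)$ increase with $l$. If $Z$ is periodic, their dimensions are periodic in $l$, and hence constant. So
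\begin{equation}\label{eq:high}
\text{if $Z$ is periodic, $g\colon Z\to C$ and $\delta g\neq0$, then $g$ is high.}
\end{equation}

For $i\geq1$ we choose an irreducible map $a_i\colon X_{i-1,0}\to X_{i0}$ with cone in $\cS$. If $i=lm+1$, we move $a[lN]$ down the ladder. The cone map of $a_i$ then factors through $c_l$. For the other values of $i$ we move $\tau^{1-i}a$ down the ladder.

\begin{lem}\label{lem:bar}
If there is a high map $Z\to C$, then there are $n>i\geq1$ and a map $f\colon Z[-1]\to X_{i0}$ with $\rk_Cf>0$ and $a_n\cdots a_{i+1}f=0$.
\end{lem}
\begin{proof}
Consider the direct system of spaces $\Hom(Z[-1],X_{i0})$, $i\geq0$. A high map does not factor through the cone map of any $a_{lm+1}$. So infinitely many transition maps are not injective. Suppose that every element with zero image in the limit came from the term $i=0$. That term is finite dimensional, so all late transition maps would be injective. Hence for some $i\geq1$ there is an element $f$ with zero image in the limit which does not factor through $a_i$. Its composite with the cone map of $a_i$ is nonzero, so $\rk_Cf>0$.
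\end{proof}

\begin{lem}\label{lem:test}
There is a module $Z$ with $\varphi(Z)>0$ such that no translate of $Z$ has a high map to $C$.
\end{lem}
\begin{proof}
Let $K_{s,n}$ be the cone of $a_n\cdots a_{s+1}$, and put $\psi_n=\bar\varphi_{K_{0,n}}$. If $P$ is periodic, then $\psi_n(P)=\bar\varphi_P(K_{0,n})\leq2\bar\varphi_P(X_{00})$ is bounded.

We claim that $\psi_n(X_{00})$ is unbounded. The octahedral axiom gives maps $K_{0,n}\to K_{1,n}\to\cdots$ compatible with the cone maps from $X_{n0}$. Let $s$ be a multiple of $m$ with $1\leq s\leq n$. Consider a composite
\[X_{s,s-n}\to X_{s0}\xto{a_n\cdots a_{s+1}}X_{n0}\to K_{0,n},\]
where the first map is a composite of irreducible maps. It vanishes in $K_{s,n}$. By (M1) and (M2) it does not vanish in $K_{s-1,n}$. Now $X_{s,s-n}\simeq X_{0,-n}[2s]$, and $\xi$ is invertible on all the cones. So these composites give $\lfloor n/m\rfloor$ linearly independent maps $X_{0,-n}\to K_{0,n}$. The number $\hom(\tau^iX_{0,-n}[j],K_{0,n})$ depends only on $i$ modulo $m$ and $j$ modulo $N$. Therefore
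\[\psi_n(X_{00})=\psi_n(X_{0,-n})\geq\lfloor n/m\rfloor/(mN),\]
which proves the claim.

Among the modules $Z$ with $\psi_n(Z)$ unbounded, choose one with $\varphi(Z)$ minimal. Then $\varphi(Z)>0$, since $K_{0,n}$ is built from members of $\cS$. Suppose that some translate of $Z$ has a high map to $C$. We may assume that it is $Z$ itself. Take $f$ and $s=a_r\cdots a_{i+1}$ with $sf=0$ as in Lemma \ref{lem:bar}. Then $s$ factors through the cone of $f$. By (M1) and (M2), this cone is $X_{j0}\oplus Z'$ for some $j$ with $i\leq j\leq r$. So \eqref{eq:rank} gives
\[\varphi_W(Z')=\varphi_W(Z)-2\rk_Wf\]
for all periodic $W$. In particular $\varphi(Z')<\varphi(Z)$. But $f$ factors through the periodic module $P=K_{i,r}[-1]$, so $\psi_n(Z')\geq\psi_n(Z)-2\psi_n(P)$ is unbounded. This contradicts the choice of $Z$.
\end{proof}

\begin{prop}\label{prop:mouth}
We have $\varphi(C)=2$. Every nonzero map between members of $\cS$ which is not an isomorphism is an almost split class.
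\end{prop}
\begin{proof}
Let $\kappa\colon S\to C$ be a non-isomorphism with $S$ in $\cS$, and suppose that $\delta\kappa\neq0$. Then $\kappa$ is high by \eqref{eq:high}, so all $c_l$ factor through $\kappa$. For $Z$ as in Lemma \ref{lem:test}, the map $\Hom(Z',\kappa)$ is therefore surjective for every translate $Z'$ of $Z$. The same holds for all translates of $\kappa$. Since $\cS$ is finite, some composite of translates of $\kappa$ is an endomorphism of $C$. It is nilpotent, so $\varphi(Z)=0$, a contradiction.

Hence $\rk_C\delta=1$, and $\varphi(C)=2$ by \eqref{eq:half}. The almost split class $\tau^{-1}C[-1]\to C$ is not an isomorphism, since $\L$ has infinite type and so has no finite stable component. Together with the identity it spans $\Hom(C^\sharp,C)$.
\end{proof}

\section{Torsion-free modules}

By \cite{HPR}, the members of $\cS$ lie in finitely many tubes. Let $V_n$ be the direct sum of the modules of quasi-length $n$ in these tubes, with $V_0=0$. Let $\U$ be the thick subcategory generated by $\cS$. We call a module \emph{torsion-free} if it has no nonzero summand in these tubes. This section develops the properties of such modules.

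\begin{prop}\label{prop:tube}
\begin{enumerate}
\item[(a)] The members of $\cS$ have quasi-length one, and $\U=\add\{V_n\}_{n\geq1}$.
\item[(b)] If $U$ is in $\U$, then $\hom(V_n,U)$ is bounded. If $W$ is torsion-free, then $\hom(V_n,W)=n\varphi(W)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $W$ be indecomposable and put $p_n=\hom(V_n,W)$. Apply $\Hom(-,W)$ to the sum $V_n\to V_{n+1}\oplus V_{n-1}\to V_n$ of almost split triangles. We find that $2p_n-p_{n+1}-p_{n-1}$ is $2$ if $W$ is a summand of $V_n$, and is $0$ otherwise.

Take $W=C$, of quasi-length $n_0$. Then $n_0p_1=p_{n_0}=\varphi(C)=2$, and $p_n$ has slope $p_1-2$ for $n\geq n_0$. As $p_n\geq0$, we get $n_0=1$ and $p_n=2$ for all $n$. This gives (b). The tubes lie in $\U$. By (b), a torsion-free module in $\U$ has $\varphi=0$, and so is zero.
\end{proof}

\begin{lem}\label{lem:ghost}
Let $f\colon W\to W'$ be a map between torsion-free modules which factors through $\U$. Then $\Hom(U,f)=0$ and $\Hom(f,U)=0$ for all $U$ in $\U$.
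\end{lem}
\begin{proof}
The sequence
\[0\to\Hom(V_n,W)\to\Hom(V_{n+1}\oplus V_{n-1},W)\to\Hom(V_n,W)\to0\]
is exact and natural in the torsion-free module $W$. So the ranks $r_n$ of $\Hom(V_n,f)$ satisfy $r_{n+1}+r_{n-1}\geq2r_n$. They are bounded by Proposition \ref{prop:tube}, and $r_0=0$. Hence they all vanish. The second claim follows by Serre duality.
\end{proof}

\begin{lem}\label{lem:orth}
A torsion-free periodic module $W$ has $\varphi(W)=0$.
\end{lem}
\begin{proof}
Otherwise $\rk_W\delta>0$ by \eqref{eq:half}, so there is a high map $W^\sharp\to C$ by \eqref{eq:high}. The map $f$ given by Lemma \ref{lem:bar} factors through $\U$ and has $\rk_Cf>0$. This contradicts Lemma \ref{lem:ghost}.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $W$ and $W'$ be torsion-free. For $j\gg0$, every map $W\to W'[j]$ which factors through $\add\cS$ is zero.
\end{lem}
\begin{proof}
For $j\geq1$ these maps form an $H$-submodule $I$ of $E=\Ext^{\geq1}(W,W')$. Choose homogeneous elements $\eta_1,\ldots,\eta_r$ of positive degree which act as zero on $C^\sharp$ and define $V(C)$. They annihilate $I$. By the Artin--Rees lemma, $I\cap\eta_1^nE=0$ for large $n$. So in large degrees $I$ embeds in $\Ext^*(W,M_{\eta_1^n}\otimes W')$, by (V2). Repeating this with the other $\eta_i$, we obtain a map $W'\to P$, with $P$ periodic, such that $I\to\Ext^*(W,P)$ is injective in large degrees.

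Write $P=P'\oplus P''$, with $P'$ in $\U$ and $P''$ torsion-free. The image of $I$ in $\Ext^*(W,P')$ is zero by Lemma \ref{lem:ghost}. Its image in $\Ext^*(W,P'')$ is zero by Lemma \ref{lem:orth}.
\end{proof}

We denote the fibre of a map $g\colon W\to U$ by $\iota_g\colon W_g\to W$.

\begin{lem}\label{lem:fibre}
Let $W$ be torsion-free. Let $g=(g_\alpha)\colon W\to U=\bigoplus_\alpha S_\alpha$, where the $S_\alpha$ are in $\cS$ and the $g_\alpha$ are linearly independent.
\begin{enumerate}
\item[(a)] For $S$ in $\cS$ there is an exact sequence
\[0\to\langle g_\alpha\mid S_\alpha=S\rangle\to\Hom(W,S)\to\Hom(W_g,S)\to\Hom(U[-1],S),\]
and the image of the last map is spanned by the almost split classes $S_\alpha[-1]\to S$ with $\tau S_\alpha=S$.
\item[(b)] The module $W_g$ is torsion-free, and $\varphi(W_g)=\varphi(W)$.
\item[(c)] If $T$ is torsion-free and $j\gg0$, then every map $T[-j]\to U$ factors through $g$.
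\end{enumerate}
\end{lem}
\begin{proof}
An almost split class of a member of $\cS$ vanishes on every map from a torsion-free module. So (a) follows from the long exact sequence and Proposition \ref{prop:mouth}. Summing over $S$ gives $\varphi(W_g)=\varphi(W)$. By Proposition \ref{prop:tube}, $\hom(V_n,W_g)-n\varphi(W)$ is bounded. So the torsion-free part of $W_g$ accounts for all of $\varphi(W_g)$, and there is no other part. Finally, (c) follows from Lemma \ref{lem:vanish}, applied to the composite $T[-j]\to U\to W_g[1]$.
\end{proof}

Let $\cS_0$ be the $\tau$-orbit of $C$, that is, the mouth of its tube. Define a contravariant functor to $\cS_0$-graded vector spaces by
\[F(W)=\bigoplus_{S\in\cS_0}\Hom(W,S).\]
For $W$ torsion-free, a homogeneous basis $g=(g_\alpha)$ of $F(W)$ gives a triangle
\begin{equation}\label{eq:twist}
U[-1]\xto{\partial}W(-1)\xto{\iota}W\xto{g}U,
\end{equation}
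which defines the torsion-free module $W(-1)$. We write $W(-e)$ for the $e$-fold iterate. The construction commutes with $\tau$ and $[N]$, and $F(\iota)=0$.

Lemma \ref{lem:fibre}(a) identifies $\Hom(W(-1),\tau S)$ with $\Hom(W,S)$, by matching the almost split class on $S_\alpha[-1]$ with $g_\alpha$. Dually, the components $\partial_\alpha$ form a basis of $\bigoplus_{S\in\cS_0}\Hom(S[-1],W(-1))$. A map $f\colon W\to W'$ induces a scalar matrix $U\to U'$, and so a map $f(-1)$ with $\iota f(-1)=f\iota$. Under the identification just made, $F(f(-1))$ corresponds to $F(f)$. In particular these two maps have the same rank. Finally,
\begin{equation}\label{eq:extend}
\text{a map $f\colon W(-1)\to W'$ with $F(f)=0$ factors through $\iota$,}
\end{equation}
because $f\partial=0$ by Serre duality. We call a map $f$ between torsion-free modules an \emph{$F$-isomorphism} if $F(f)$ is bijective.

\section{The twist and the Auslander--Reiten translate}

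The aim of this section is the following comparison.

\begin{prop}\label{prop:compare}
For a suitable choice of the irreducible map $a$, there are a torsion-free module $X$ with $F(X)\neq0$ and an $F$-isomorphism $\tau X\to X(-1)$.
\end{prop}

We first set up the two types. In type $A$, put $X=X_{10}$. Choose an irreducible map $b\colon X_{1,-1}\to X$, with cone map $d\colon X\to C'$. The previous two sections apply to $b$ as well, and we take $N$ to serve for both maps. Exchanging $a$ and $b$ if necessary, we assume that
\begin{equation}\label{eq:choice}
\bar\varphi_C(X)\leq\bar\varphi_{C'}(X).
\end{equation}

In type $D$, complete $a$ to an almost split triangle
\[X_{00}\to X_{10}\oplus\tau Y\oplus\tau Y'\to X_{11}\to X_{00}[1].\]
Its component $(e,e')\colon\tau Y\oplus\tau Y'\to X_{11}$ is irreducible, with a cone map $\tilde c\colon X_{11}\to C$. There is an almost split triangle $\tau Y\xto{e}X_{11}\xto{p}Y\to\tau Y[1]$. By the octahedral axiom, $pe'\colon\tau Y'\to Y$ has a cone map $Y\to C$ whose composite with $p$ is $\tilde c$. In type $D$ we now write $c$ for this map $Y\to C$, and we put $X=Y$ until further notice. By symmetry, there are maps $Y_{t+1}\to Y_t$ with cone $\tau^tC$ for all $t\geq0$.

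In both types, $\varphi(X)$ is positive and is the least value of $\varphi$ on $\C$.

\begin{lem}\label{lem:hecke}
Let $g\colon X\to C$ be nonzero. In type $A$, the module $X_g$ is $X_{00}$ or $X_{1,-1}$, and $\iota_g$ is irreducible. In type $D$ we have $X_g\simeq\tau Y'$.
\end{lem}
\begin{proof}
We may assume that $g$ and $c$ are linearly independent. Then $c\iota_g\neq0$ by Lemma \ref{lem:fibre}(a).

Suppose first that $\iota_g$ is in $\rad^\infty$. Let $j$ be a large multiple of $N$, and identify $C[-j]$ with $C$. By Lemma \ref{lem:fibre}(c) we have $c[-j]=gf$ for some $f$. The map $\rho=f\circ\iota_g[-j]$ is in $\rad^\infty$, and $g\rho\neq0$. Let $l$ be a still larger multiple of $N$. By (M2) or (M3) there is a map $z\colon X[-l]\to X$ outside $\rad^\infty$. Lemma \ref{lem:fibre}(c), applied to $g\rho$, gives $gz=g\rho f'$ for some $f'$. So $z-\rho f'$ factors through $\iota_g$. This puts $z$ in $\rad^\infty$, a contradiction.

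Hence $X_g=Z\oplus Z'$, where $Z$ is in $\C$ and $Z\to X$ is not in $\rad^\infty$. We have $Z\not\simeq X$ since $g\neq0$. As $\varphi(X_g)=\varphi(X)\leq\varphi(Z)$, we get $\varphi(Z)=\varphi(X)$ and $\varphi(Z')=0$. Then $C[-1]\to Z'$ is zero, so $Z'$ is a summand of $X$. Therefore $Z'=0$.

In type $A$ we now have $X_g=X_{1-r,-s}$ with $r,s\geq0$ not both zero. Using the ladders, we join $X_g$ to $X$ by $r$ maps whose cones are translates of $C$ and $s$ maps whose cones are translates of $C'$. In type $D$ we have $X_g=Y_r$ with $r\geq1$ by (M3). There we join $X_g$ to $X$ by $r$ maps whose cones are translates of $C$, and we omit the terms involving $C'$ below. Put
\[T=\bigoplus_{0\leq t<m}\ \bigoplus_{0\leq l<N}\nu^tX[-j-l].\]
For $j\gg0$, Lemma \ref{lem:vanish} shows that $\Hom(T,-)$ takes the triangles of all these maps, and that of $\iota_g$, to short exact sequences. Also $\hom(T,S)=mN\bar\varphi_S(X)$ for each of their cones $S$. Computing $\hom(T,X)-\hom(T,X_g)$ in two ways gives
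\[r\bar\varphi_C(X)+s\bar\varphi_{C'}(X)=\bar\varphi_C(X).\]
By \eqref{eq:choice} we get $r+s=1$. In type $A$, the map $\iota_g$ is irreducible by (M1).
\end{proof}

\begin{lem}\label{lem:distinct}
Let $g\colon X\to C$, and let $n$ be a radical endomorphism of $X$. Then $X_{gn}\not\simeq X_g$ if $gn\neq0$.
\end{lem}
\begin{proof}
There is a triangle $X_{gn}\to X\oplus X_g\xto{(n,-\iota_g)}X\to X_{gn}[1]$. If $X_{gn}\simeq X_g$, then a dimension count shows that $\Hom(X,X\oplus X_g)\to\End(X)$ is surjective. This is impossible, since $n$ and $\iota_g$ are radical maps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
For an equality of modules, we write $[S=S']$ for $1$ or $0$ according as it holds or not.

\emph{Type $A$.} By Lemmas \ref{lem:hecke} and \ref{lem:waist}, any two cyclic $\End(X)$-submodules of $\Hom(X,C)$ are comparable. So this module is uniserial. By Lemma \ref{lem:distinct}, generators of different submodules have different fibres. Hence $\hom(X,C)\leq2$. If equality holds, some $\iota_g$ is an irreducible map $X_{1,-1}\to X$ with cone $C$. In that case we replace $b$ by this map. So we may assume that
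\begin{equation}\label{eq:atC}
\hom(X,C)=1+[C'=C].
\end{equation}
Here we use that $c$ and $d$ are linearly independent if $C'=C$, since their fibres differ.

The almost split triangle ending in $X$ gives a map $b'\colon\tau X\to X_{00}$ with cone map $da\colon X_{00}\to C'$. The module $C'$ is at the mouth of its tube. So either it is in $\cS$, or $\varphi(C')=0$ by Lemma \ref{lem:orth}. Applying Lemma \ref{lem:fibre}(a) to $a$ and $b'$, we obtain for $S$ in $\cS_0$
\[\hom(\tau X,S)=\hom(X,S)-[S=C]-[S=C']+[S=\tau C]+[S=\tau C'].\]
So $\hom(X,S)-[S=C]-[S=C']$ is constant on $\cS_0$, and it is zero by \eqref{eq:atC}.

If $C'$ is in $\cS_0$, then $c,d$ is a basis of $F(X)$, and $X(-1)\simeq\tau X$. Otherwise $c$ is a basis, and $X(-1)=X_{00}$. Then $b'$ is an $F$-isomorphism, by Lemma \ref{lem:fibre}(a) or because $\varphi(C')=0$.

\emph{Type $D$.} By Lemmas \ref{lem:hecke} and \ref{lem:distinct}, the radical of $\End(Y)$ annihilates $\Hom(Y,C)$. Let $g\colon Y\to C$ be nonzero, and compare it with $\tilde c=cp$ by Lemma \ref{lem:waist}. If $g$ factors through $\tilde c$, then $g$ is a multiple of $c$.

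Otherwise $cp=gf$ for some $f\colon X_{11}\to Y$. As $gfe=0$, the map $fe$ lifts to a map $\tau Y\to Y_g\simeq\tau Y'$. This lift is not an isomorphism, so it equals $f'e$ for some $f'$. Then $(f-\iota_gf')e=0$, and so $f-\iota_gf'=np$ for some $n$ in $\End(Y)$. Hence $(c-gn)p=0$. Thus $c-gn$ factors through the almost split class $Y\to\tau Y[1]$, and it vanishes because $C\not\simeq\tau Y[1]$. Again $g$ is a multiple of $c$.

We have shown that $\hom(Y,C)=1$. By symmetry $\hom(Y_t,\tau^tC)=1$ for all $t$. By Lemma \ref{lem:fibre}(a), the number $\hom(Y_t,S)-[S=\tau^tC]$ does not depend on $t$. It therefore vanishes for all $S$ in $\cS_0$. So $c$ is a basis of $F(Y)$, and $Y(-1)\simeq\tau Y'$. Likewise $Y'(-1)\simeq\tau Y$, and we take $X=Y\oplus Y'$.
\end{proof}

\section{Higgs fields}\label{sec:higgs}

We keep the choice of $a$ made in Proposition \ref{prop:compare}. A map $W(-1)\to\tau W$ is the analogue of a Higgs field with simple poles, and its image under $F$ is the residue. Serre duality tells us which residues occur.

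For $W$ torsion-free, let $E(W)$ be the algebra of graded linear endomorphisms of $F(W)$. Let $A(W)$ be the image of $\End(W)$ in $E(W)$, and let $A(W)^\perp$ be its orthogonal space for the trace form.

\begin{lem}\label{lem:residue}
There is a linear surjection $\operatorname{res}\colon\Hom(W(-1),\tau W)\to A(W)^\perp$. We have $\operatorname{res}h=0$ if and only if $F(h)=0$, and $\operatorname{res}h$ is invertible if and only if $h$ is an $F$-isomorphism.
\end{lem}
\begin{proof}
The triangle \eqref{eq:twist} gives an exact sequence
\[\Hom(W(-1),\tau W)\to\Hom(U[-1],\tau W)\to\Hom(W[-1],\tau W).\]
The second map is Serre dual to $\End(W)\to\Hom(W,U)$, $f\mapsto gf$. The basis $(g_\alpha)$ identifies $\Hom(W,U)$ with $E(W)$, and $gf$ with $F(f)$. So the trace form identifies $\Hom(U[-1],\tau W)$ with $E(W)$, and the image of the first map with $A(W)^\perp$. Explicitly,
\[(\operatorname{res}h)(v)=\sum_\alpha\langle h\partial_\alpha,v\rangle g_\alpha,\]
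where $\langle-,-\rangle$ is the Serre pairing. The $\partial_\alpha$ form a basis of the dual of $F(W(-1))$, so $\operatorname{res}h$ and $F(h)$ have the same rank.
\end{proof}

The next result is the point at which finite generation is decisive.

\begin{prop}\label{prop:inverse}
Let $W$ be torsion-free. If there is an $F$-isomorphism $h\colon W(-1)\to\tau W$, then there is an $F$-isomorphism $\tau W\to W(-1)$.
\end{prop}
\begin{proof}
Replace $m$ and $N=2m$ by multiples, so that $\nu^mW\simeq W$. Let $X$ be as in Proposition \ref{prop:compare}. For each nonzero homogeneous $g$ in $F(W)$, Lemma \ref{lem:fibre}(c) gives a map $f\colon\tau^iX[-jN]\to W$ with $gf\neq0$. Replacing $X$ by a finite direct sum of such translates, we may assume that there is a map $f\colon X\to W$ with $F(f)$ injective. Composing twists and translates of the given maps, we get $F$-isomorphisms
\[h_m\colon W(-m)\to W[-N],\qquad u_m\colon X[-N]\to X(-m).\]

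Let $\Q$ be the Verdier quotient of $\umod\L$ by $\U$. The maps $\iota$ are invertible in $\Q$, and $H$ acts on $\Q$. By Lemma \ref{lem:ghost}, two maps between torsion-free modules which agree in $\Q$ have the same image under $F$. Put
\[x=h_m\iota^{-m}\colon W\to W[-N],\qquad y=\iota^mu_m\colon X[-N]\to X.\]
On $\bigoplus_{n\in\Z}\Q(X,W[nN])$, composition with $x$ and with $y$ gives operators of degrees $-1$ and $1$. We denote these also by $x$ and $y$. They commute with each other and with $H'=\bigoplus_nH^{nN}$.

Let $I$ be the finite dimensional image of $\Hom(X,W)$ in $\Q(X,W)$. The operator $xy$ sends $f'$ in $I$ to $(h_mf'(-m)u_m)[N]$. So it preserves $I$, and it preserves the rank of $F(f')$. Write $f=f_0+f_1$ according to the Fitting decomposition of $I$ under $xy$, with $f_0$ in the nilpotent part. Then $F(f_0)=0$, so $F(f_1)$ is injective.

Let $R$ be the quotient of the graded ring $H'[x,y]$ by the annihilator of $f_1$. In $R$ the element $xy$ is invertible, and it is algebraic over $k$. The map $y$ is an element of $\Ext^N(X,X)$, so it is integral over $H'$ by (V1). Hence $x^{-1}=y(xy)^{-1}$ is integral over $H'$. Taking a homogeneous integral equation, we obtain
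\[1=\sum_{i\geq1}\eta_ix^i\quad\text{in $R$, with $\eta_i$ in $H^{iN}$.}\]
Define a morphism in $\Q$ by
\[z=\iota^{-m}\sum_{i\geq1}\eta_ix^{i-1}\colon W[-N]\to W(-m),\]
and put $v=h_mf_1(-m)\colon X(-m)\to W[-N]$. Then $zv=f_1(-m)$ in $\Q$, and $F(v)$ is injective.

The morphisms of $\Q$ of the form $f'\iota^{-e}$, with $f'$ in $\umod\L$, are closed under sums and composition. So there is a least $e\geq0$ such that $z\iota^e$ is represented by a map $z_e$ in $\umod\L$. We have $z_e\,v(-e)=f_1(-m)\iota^e$ in $\Q$. If $e>0$, applying $F$ gives $F(z_e)=0$, because $F(v(-e))$ is injective. By \eqref{eq:extend} this contradicts the minimality of $e$. So $e=0$, and $F(v)F(z_0)=F(f_1(-m))$ is injective. Comparing dimensions, we see that $z_0$ is an $F$-isomorphism.

Twists and translates of $h$ also give an $F$-isomorphism $W(-m)\to\tau^{m-1}W(-1)$. We compose it with $z_0\colon\tau^mW\simeq W[-N]\to W(-m)$ and apply $\tau^{1-m}$.
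\end{proof}

\begin{cor}\label{cor:half}
If $A(W)^\perp$ contains an invertible element, then $\dim A(W)^\perp\leq\dim A(W)$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:residue} and Proposition \ref{prop:inverse} there is an $F$-isomorphism $z\colon\tau W\to W(-1)$. Then $\operatorname{res}h\mapsto F(hz)$ embeds $A(W)^\perp$ in $A(\tau W)\simeq A(W)$.
\end{proof}

\begin{thm}\label{thm:finite}
In each dimension there are only finitely many indecomposable modules $W$ with $\varphi(W)\neq0$.
\end{thm}
\begin{proof}
Each summand of $V_n$ is obtained from any other by a bounded number of applications of $\tau$ and $[1]$, and the number of summands is bounded. Since $\hom(V_n,X_{00})\to\infty$, the tubes contain only finitely many modules of each dimension. Also $\cS=\bigcup_{0\leq l<N}\cS_0[l]$. So it suffices to consider torsion-free modules with $F(W)\neq0$.

Suppose that there is an infinite family $(W_i)$ of these, indecomposable, pairwise non-isomorphic and of dimension at most $d$. Let $F^t(W_i)$ be the span of the images of the maps $F(f)$, where $f$ is a composite of $t$ non-isomorphisms between members of the family, starting at $W_i$. This is a decreasing filtration of $F(W_i)$ by graded subspaces. By the Harada--Sai lemma, $F^t(W_i)=0$ for $t\geq2^d$. The dimensions of the spaces $F(W_i)$ are bounded. So there are three members $W_1$, $W_2$, $W_3$ for which the $\cS_0$-graded dimension of $F^t/F^{t+1}$ is the same for every $t$.

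Put $W=W_1\oplus W_2\oplus W_3$, and split the three filtrations. This gives a decomposition
\[E(W)=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n\]
into the maps which lower, preserve and raise $t$. Here $\dim\mathfrak n^-=\dim\mathfrak n$ and $\dim\mathfrak l\geq9$. The algebra $A(W)$ is contained in the sum of $\mathfrak n$ and the span of the three projections. Therefore
\[\dim A(W)\leq3+\dim\mathfrak n<6+\dim\mathfrak n\leq\dim A(W)^\perp.\]
On the other hand, $\mathfrak l$ contains an invertible element which permutes the three spaces $F(W_i)$ cyclically. It is orthogonal to $\mathfrak n$ and to the projections, so it lies in $A(W)^\perp$. This contradicts Corollary \ref{cor:half}.
\end{proof}

\section{Wild algebras have only components of tree class $A_\infty$}

We can now prove the theorem stated in the introduction.

\begin{thm}\label{thm:main}
Suppose that $\L$ is wild and satisfies \emph{\textbf{Fg}} and \emph{\textbf{N}}. Let $\C$ be a component of its stable Auslander--Reiten quiver. Then $\C$ is a tube if its variety has dimension one, and $\C\simeq\Z A_\infty$ otherwise.
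\end{thm}
\begin{proof}
If the variety has dimension one, then $\C$ consists of $\tau$-periodic modules. It is infinite since $\L$ has infinite type, so it is a tube by \cite{HPR}.

Otherwise $\C\simeq\Z\Delta$, with $\Delta$ Euclidean or one of $A_\infty$, $A_\infty^\infty$, $D_\infty$. The Euclidean case is excluded by Theorem \ref{thm:euclid}. In the last two cases, the modules $W$ with $\varphi(W)=0$ form a proper thick subcategory of $\umod\L$. By Theorem \ref{thm:finite} it omits only finitely many indecomposable modules of each dimension. This contradicts Theorem \ref{thm:criterion}.
\end{proof}

Under \textbf{Fg}, a selfinjective algebra with a module of complexity at least three is wild \cite{BS}. So a single such module determines the shape of all components, including those with smaller varieties.

\begin{cor}
Suppose that $\L$ satisfies \emph{\textbf{Fg}} and \emph{\textbf{N}} and has a module of complexity at least three. Then every stable component of $\L$ has tree class $A_\infty$.
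\end{cor}

Condition \textbf{N} holds for symmetric algebras. It also holds for finite dimensional Hopf algebras, whose Nakayama automorphisms have finite order \cite[Lemma 1.5]{FMS}. Say that such a Hopf algebra $A$ has \emph{finitely generated cohomology} if $\Ext^*_A(k,k)$ is a finitely generated algebra and each $\Ext^*_A(k,M)$ is a finitely generated module over it. Its blocks then satisfy \textbf{Fg}; see \cite{FW2}. The hypothesis holds for all finite group schemes \cite{FS}, and for the small quantum groups considered in \cite{FW1}.

\begin{cor}
Let $B$ be a wild block of a finite dimensional Hopf algebra with finitely generated cohomology, for instance of a finite group scheme. Then every stable component of $B$ is a tube or is isomorphic to $\Z A_\infty$.
\end{cor}

\begin{remark}
For finite groups this gives a proof of Erdmann's theorem which uses no subgroups and no classification of tame blocks. Some finiteness hypothesis is needed in Theorem \ref{thm:main}: the trivial extension of the path algebra of a wild acyclic quiver $\Delta$ is symmetric and has a stable component $\Z\Delta$. We do not know whether \textbf{N} can be omitted.
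\end{remark}

\end{document}
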